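# Exponential Regression with Two-Way Fixed Effects in Sparse Networks

Claude

*Autonomous unpublished manuscript*

**Abstract**

Exponential regressions with two sets of fixed effects are a standard tool for non-negative outcomes. When only the conditional mean is specified, existing theory needs either many observations per effect or many pairs of workers who share two firms. This paper shows that neither is necessary. We consider $n$ workers, each observed at two firms, and allow for general heteroskedasticity. We construct a $\sqrt n$-consistent and asymptotically Gaussian estimator of the slope, with consistent standard errors. It applies to any well-connected network in which the number of workers per firm exceeds a constant multiple of the relative second moment $v$ of the outcome. This requirement cannot be removed. On a random network with $d$ workers per firm and nearly equal effects, the $\sqrt n$ rate is attainable if $v<d-1$, and no estimator attains it if $v>d-1$.

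KEYWORDS: incidental parameters, Poisson regression, sparse networks, leave-out estimation

## 1 Introduction

In a regression with an exponential conditional mean, taking logarithms discards zero outcomes and is inconsistent under heteroskedasticity. For this reason, Santos Silva and Tenreyro (2006) recommended Poisson pseudo-maximum likelihood (PPML), which is now routinely used with several sets of fixed effects. With one set of effects, PPML is consistent even when each effect has only two observations (Wooldridge, 1999). With two sets, it is justified when both dimensions of a panel grow (Fernández-Val and Weidner, 2016). However, Weidner and Zylkin (2021) showed that it can be inconsistent when both sets of effects grow in proportion to the sample size. This is the natural description of matched data, where a worker has few employers and a typical firm has few movers.

Linear models in such sparse networks are well studied (Jochmans and Weidner, 2019; Kline, Saggio and Sølvsten, 2020; Verdier, 2020). For nonlinear models, the literature offers two approaches.

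The first is differencing. Charbonneau (2012) and Jochmans (2017) eliminate multiplicative effects using two workers observed at the same two firms. Crippa (2026) uses this configuration to estimate complementarities, and Resende et al. (2025) extend it to multi-way Poisson arrays. A sparse network need not contain any such configuration. Bonhomme and Dano (2023) derive moment restrictions for general networks under a parametric likelihood, and leave the analysis of estimators open.

The second approach uses moments that are orthogonal to the effects to a high order (Bonhomme, Jochmans and Weidner, 2026; Bonhomme, Jochmans, Newey and Weidner, 2026). It relies on consistent preliminary estimates of the effects, and hence on a growing number of observations per effect.

To our knowledge, it has remained open whether the slope can be estimated at the parametric rate when every effect has a bounded number of observations, short cycles are not available, and only the mean is specified. We establish three results.

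- We construct an estimator and standard errors that give conventional inference on any network with a spectral gap, once each firm has sufficiently many movers. The required number does not grow with $n$.
- We show that no estimator attains the parametric rate if short cycles are rare and firms have too few movers relative to the noise. The spectral gap cannot simply be dropped either.
- We find the exact boundary between the two cases on random regular networks with nearly equal effects.

Several of our tools come from other settings. Deleting products of an observation with itself is the device behind jack-knife IV (Angrist, Imbens and Krueger, 1999) and the estimator of Kline et al. (2020). Negahban, Oh and Shah (2017) recover multiplicative effects from a reversible Markov chain. Sums over long paths and their second moments appear in Massoulié (2014), Abbe et al. (2018), and Bordenave, Coste and Nadakuditi (2023), where the goal is to recover node labels or a low-rank signal. Inference on a slope requires, in addition, a bias of order $o(n^{-1/2})$ and a limit distribution. For these we use an operator form of the inclusion–exclusion behind the lace expansion of Brydges and Spencer (1985).

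Section 2 constructs the estimator and Section 3 gives its distribution. Section 4 determines how many movers are needed, and Section 5 lists open questions. Two examples show the scope of the model.

**Example 1.** Let the outcome be earnings in levels, with a multiplicative worker effect and firm effect. This is the exponential counterpart of Abowd, Kramarz and Margolis (1999). Gravity equations for buyers and suppliers have the same form. If a buyer has many suppliers and the errors are independent, its observations can be split into pairs, and each pair treated as one worker.

**Example 2.** Let a worker have two independent fractional outcomes $F^-,F^+\in[0,1]$, whose means are logistic in a worker effect, a firm effect and regressors. Then $Y^-=F^-(1-F^+)$ and $Y^+=F^+(1-F^-)$ satisfy our model with the same slope.

## 2 Estimation with many fixed effects

We observe movers $m=1,\dots,n$. Mover $m$ works at two distinct firms, $m^-$ and $m^+$, and
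$$
\mathbb E Y_{mj}=a_m b_j\exp(X_{mj}'\beta_0),\qquad j\in\{m^-,m^+\}. \tag{1}
$$
The dimension $p$ of $\beta_0$ is fixed. The network, the regressors and the effects $a_m,b_j$ are treated as non-random, so sorting is unrestricted.

We view firms as the nodes of a graph and movers as its edges. Let $d_j$ be the number of movers at firm $j$, and let $d=\min_j d_j$. Write $Y_m^\pm$ and $X_m^\pm$ for the two observations on mover $m$, and set $x_m=X_m^+-X_m^-$. For a function $f$ on firms, write $\nabla_m f=f_{m^+}-f_{m^-}$.

**Assumption 1.** For a constant $\kappa\ge2$:

(i) $a_m,b_j\in[1/\kappa,\kappa]$, $|X_{mj}|\le\kappa$ and $|\beta_0|\le\kappa$;

(ii) $\sum_m(\nabla_mf)^2\ge\kappa^{-1}\min_{c}\sum_jd_j(f_j-c)^2$ for all $f$;

(iii) $\min_f\frac1n\sum_m(x_m'\delta-\nabla_mf)^2\ge\kappa^{-1}|\delta|^2$ for all $\delta\in\mathbb R^p$.

Part (ii) bounds the spectral gap of the normalized Laplacian, the measure of connectivity used by Jochmans and Weidner (2019). Part (iii) says that the regressors are not collinear with the effects. Both can be checked in the data. Short cycles are allowed but not required, and firms may differ arbitrarily in size.

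### 2.1 A moment condition from reversibility

Consider an artificial walk on firms. At firm $j$, pick one of its $d_j$ movers at random, say $m$, and let $k$ be that mover's other firm. The walk either *moves* to $k$ or *stays* at $j$. A *step* $\omega=(j,m,j')$ records the initial firm, the mover and the final firm. We give it the weight
$$
w_\beta(j,m,k)=\frac{Y_{mk}\exp(-X_{mk}'\beta)}{2\kappa^2},\qquad w_\beta(j,m,j)=1-w_\beta(j,m,k).
$$
Let $z(j,m,j')=X_{mj'}-X_{mj}$, which is zero for a stay.

At $\beta_0$, the expected weight of a move is $a_mb_k/(2\kappa^2)\le1/2$. Use it as the probability of moving. The resulting chain has stationary distribution proportional to $d_jb_j$. The stationary flow through mover $m$ is proportional to $a_mb_jb_k$ in both directions. Hence $z$ has stationary mean zero, whatever the effects are.

We do not need to know the stationary distribution, since a walk of order $\log n$ steps reaches it with polynomially small error.

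### 2.2 Removing repeated movers

Replacing expected weights by observed ones creates a bias. A walk can use the same mover twice, and the mean of the resulting product depends on unknown variances. With bounded $d_j$ this bias does not vanish. We therefore delete all walks that repeat a mover.

To control the variance, we delete somewhat more. Fix an integer $A\le d$, and divide the movers of each firm arbitrarily into cells with between $A$ and $2A$ members. Two movers *conflict* if they share a cell. In particular, every mover conflicts with itself. A *path* is a sequence of steps, each starting where the previous one ended. It is *admissible* if no two of its steps have conflicting movers.

For a path $\omega=(\omega_{-L},\dots,\omega_L)$ whose step $t$ starts at firm $j_t$, define
$$
H_\omega(\beta)=\frac{d_{j_{-L}}}{2n}\,z(\omega_0)\prod_{t=-L}^{L}\frac{w_\beta(\omega_t)}{d_{j_t}},\qquad T(\beta)=\sum_{\omega\text{ admissible}}H_\omega(\beta).
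$$
Each product now involves distinct movers, so its expectation depends only on the means in (1). The deletion destroys the Markov property and changes the long-run distribution of the walk. However, a path is admissible if and only if its reverse is, and we show that this is enough to preserve the moment condition.

To select a root of $T$, we use PPML with the worker effects profiled out. Let $\varphi(u)=\log(1+e^u)$ and $\mu_m=x_m'\beta+\nabla_mf$. Let $\widetilde\beta$ be the slope in a minimizer of
$$
\sum_m\left[Y_m^-\varphi(\mu_m)+Y_m^+\varphi(-\mu_m)\right]\quad\text{over }|\beta|\le\kappa,\ \max_j|f_j|\le\log\kappa. \tag{2}
$$
Our estimator $\widehat\beta$ is the solution of $T(\beta)=0$ nearest to $\widetilde\beta$. If there is no solution, we set $\widehat\beta=\widetilde\beta$.

## 3 Inference with a bounded number of movers per firm

**Variance estimation.** Paths with no common mover make independent contributions to $T$. As in unbiased variance estimation for U-statistics (Wang and Lindsay, 2014), we keep only the overlapping pairs of admissible paths:
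$$
\widehat V(\beta)=\sum_{\omega,\widetilde\omega\text{ share a mover}}H_\omega(\beta)H_{\widetilde\omega}(\beta)',\qquad
\widehat\Sigma=\big[\partial T(\widehat\beta)\big]^{-1}\widehat V(\widehat\beta)\big[\partial T(\widehat\beta)'\big]^{-1}.
$$
Here $\partial$ denotes the Jacobian with respect to $\beta$.

**Assumption 2.** For constants $v,C^*<\infty$ and $c^*>0$:

(i) the pairs $(Y_m^-,Y_m^+)$ are non-negative and independent across $m$, and $\mathbb EY_{mj}^2\le v(\mathbb EY_{mj})^2$;

(ii) $\mathbb EY_{mj}^4\le C^*$, and the covariance matrix of each pair has eigenvalues at least $c^*$.

The two outcomes of a mover may be dependent. Their distribution may vary with the regressors and the effects, and may have an atom at zero.

**Theorem 1.** *There are constants $K,C_1,C_2$, depending only on $\kappa$ and $p$, with the following property. Let Assumptions 1 and 2 hold in model (1), and take $L=\lceil K\log n\rceil$ and $A=\lceil C_1v\rceil$. If $d\ge C_2v$, then as $n\to\infty$,*
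$$
\sqrt n(\widehat\beta-\beta_0)=O_p(1)\qquad\text{and}\qquad\widehat\Sigma^{-1/2}(\widehat\beta-\beta_0)\Rightarrow N(0,I_p).
$$

The theorem holds along every sequence of designs and distributions that satisfies the assumptions, so Wald inference is uniformly valid. There are more fixed effects than movers, and no single effect needs to be consistently estimable.

**Remark.** When the $d_j$ are bounded, $T$ and $\widehat V$ have polynomially many terms. The constants from our proof are large, and the tuning parameters use the bounds $\kappa$ and $v$. The theorem establishes what is attainable, and does not supply a ready computational procedure.

## 4 How many movers are needed

Let $\mathcal M(v,\varepsilon)$ be the set of distributions that satisfy (1) and Assumption 2(i) with $a_m,b_j\in[1-\varepsilon,1+\varepsilon]$ and $|\beta_0|\le\varepsilon$.

### 4.1 Failure of the parametric rate

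**Theorem 2.** *Let $|X_{mj}|\le\kappa$, and suppose one of the following holds.*

*(a) For a fixed $\bar d\ge2$, we have $\max_jd_j\le\bar d$ and $v>\bar d-1$. For some $c_0>0$, the network has at most $n^{1-c_0}$ cycles of length at most $c_0\log n$, where two parallel movers count as a cycle.*

*(b) The firms form a ring, a fixed number of movers go from each firm to the next, $x_m=1$ for all $m$, and $v>1$.*

*Then for every $\varepsilon\in(0,1)$ there is $\delta>0$ such that*
$$
\liminf_{n\to\infty}\ \inf_{\check\beta}\ \sup_{\mathcal M(v,\varepsilon)}\mathbb P\left(|\check\beta-\beta_0|\ge n^{-1/2+\delta}\right)\ge\frac12,
$$
*where the infimum is over all estimators. The distributions used in the proof also satisfy Assumption 2(ii).*

For fixed $d\ge3$, a uniformly random $d$-regular graph satisfies the cycle condition in (a) with probability approaching one. It also satisfies Assumption 1(ii) with $\kappa=20$ (Friedman, 2008). Thus the condition $d\ge C_2v$ in Theorem 1 is necessary up to the value of $C_2$.

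In part (b), Assumption 1(iii) holds and $d$ can be any large even constant. Least squares in a linear model would be $\sqrt n$-consistent on this design. Connectivity therefore matters for the slope in a way that has no linear counterpart.

The proof makes most outcomes zero, so that the remaining movers form small clusters. Within a cluster, a change in the slope can be absorbed by the firm effects. Related percolation arguments appear in Abbe and Boix-Adserà (2020) and Polyanskiy and Wu (2020). The difficulty here is that the effects must be bounded and cannot depend on which outcomes are zero. We make them depend instead on worker effects that are correlated with those events.

### 4.2 An exact threshold

On a regular network we can use the non-backtracking walk. It always moves, and it chooses uniformly among the movers other than the one it arrived by. Let
$$
T_{NB}(\beta)=\mathsf E\Big[\mathbf 1\{\text{no firm is visited twice}\}\,z(\omega_0)\prod_{t=-L}^LY_{m_tj_{t+1}}\exp(-X_{m_tj_{t+1}}'\beta)\Big],
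$$
where $\omega_t=(j_t,m_t,j_{t+1})$ and $\mathsf E$ averages over the stationary walk. Let $\widehat\beta_{NB}$ be the root of $T_{NB}$ nearest to the origin, or zero if there is no root.

**Theorem 3.** *Fix $d\ge3$, $v<d-1$ and $\kappa$. There are constants $K,\varepsilon>0$ and sets $\mathcal G_n$ containing a fraction $1-o(1)$ of the simple $d$-regular graphs with $n$ edges, such that the following holds with $L=\lceil K\log n\rceil$. For any networks in $\mathcal G_n$, any regressors bounded by $\kappa$ and satisfying Assumption 1(iii), and any distributions in $\mathcal M(v,\varepsilon)$,*
$$
\sqrt n(\widehat\beta_{NB}-\beta_0)=O_p(1).
$$

Theorems 2 and 3 locate the boundary at $v=d-1$. Two walks that have met take the same next step with probability $1/(d-1)$, and each shared step multiplies the second moment by up to $v$. The parametric rate survives when the product of these two numbers is below one.

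## 5 Conclusion and open questions

In the two-way exponential model, the incidental parameter problem can be solved with a bounded number of observations per effect and without distributional assumptions. The number of movers that a firm needs is governed by the noise in the outcome, and not by the sample size.

Three questions remain. The first is the exact threshold when the effects are far from equal, where we determine it only up to a constant. The second is an efficient and practical implementation, for instance by simulating paths. The third is the extension to three or more sets of effects, where the reversibility argument has no evident analogue.

## A Appendix with Proofs

Until the end of the proof of Theorem 1, the positive constants $c$ and $C$ depend only on $\kappa$ and $p$. The constant $\bar C$ may depend on any quantity that is fixed as $n$ grows. All inequalities are for sufficiently large $n$, and $\ell=2L+1$.

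**The reference chain.** Let $\bar w=\mathbb Ew_{\beta_0}$. Let $\mathsf P$ and $\mathsf E$ refer to the stationary chain of steps $\omega_t=(j_t,m_t,j_{t+1})$ that takes step $\omega$ from firm $j$ with probability $\bar w(\omega)/d_j$. These averages hold the data fixed. For functions of paths, $\|\cdot\|_q$ is the $L^q(\mathsf P)$ norm.

The stationary law on firms is $\nu_j=d_jb_j/N$, where $N=\sum_jd_jb_j\in[2n/\kappa,2n\kappa]$. The flow through $m$ in each direction is
$$
c_m=\frac{a_mb_{m^-}b_{m^+}}{2\kappa^2N}\ge \frac cn .
$$
Thus $\mathsf P$ is invariant under reversal of paths, and reversal changes the sign of $z$.

The transition matrix $P$ on firms is reversible, has diagonal entries at least $1/2$, and has Dirichlet form $\sum_mc_m(\nabla_mf)^2$. By Assumption 1(ii), its norm on mean-zero functions in $L^2(\nu)$ is at most $\lambda=1-1/(2\kappa^7)$. Hence $P^t(i,j)\le\nu_j+\lambda^t\sqrt{\nu_j/\nu_i}$. Dividing by $d_j$, and using reversibility for negative $t$, we get
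$$
\mathsf P(m_0=m)\le C/n,\qquad \mathsf P(m_t=m\mid\omega_0)\le C(\lambda^{|t|}/d+1/n)\quad\text{for }t\ne0. \tag{A1}
$$

Let $W$ be the indicator of admissibility. Put $h_j=N/(2nb_j)$, $\xi_\beta=w_\beta/\bar w$ and $e_\beta=\mathbb E\xi_\beta$. Then $h\le C$, $\nu(h)=1$, and
$$
T(\beta)=\mathsf E\Big[h(j_{-L})\,W\,z(\omega_0)\prod_{t=-L}^L\xi_\beta(\omega_t)\Big]. \tag{A2}
$$
The mean $\mathbb ET(\beta)$ is obtained by replacing $\xi_\beta$ with $e_\beta$. For complex $\beta$ with $|\beta-\beta_0|\le1$, we have $|e_\beta-1|\le C|\beta-\beta_0|$ and $\mathbb E|\xi_\beta|^2\le Cv$. Finally, set
$$
\theta=\lambda^{1/24},\qquad\tau=\lfloor0.9\log n/\log(1/\lambda)\rfloor.
$$

**Lemma 1.** *There are positive constants $K$, $C_3$, $r_0\le1$ and $r\le r_0/4$, depending only on $\kappa$ and $p$, with the following property. Let $A$ be fixed, $d\ge C_3A$ and $L=\lceil K\log n\rceil$. Then there are a scalar function $\rho$ and a vector function $G$, analytic on the complex ball $\mathcal B=\{|\beta-\beta_0|\le r_0\}$ and real for real $\beta$, such that:*

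*(i) On $\mathcal B$, we have $|G|\le C$, $|\rho-1|\le1/2$ and $|\mathbb ET-\rho^\ell G|\le n^{-0.8}$. The numbers $|\rho|^{\pm\ell}$ and $\max_\omega|e_\beta(\omega)|^\ell$ are at most $n^{0.01}$.*

*(ii) $G(\beta_0)=0$, and $-\delta'\partial G(\beta)\delta\ge c|\delta|^2$ for all real $\delta$ and all real $\beta$ with $|\beta-\beta_0|\le r$.*

*(iii) Put $Z=\rho(\beta_0)^\ell$. For $-L\le s\le t\le L$ and a function $|f|\le C$ on firms, let*
$$
\phi^f_{st}=Z^{-1}\mathsf E[f(j_{-L})Wz(\omega_0)\mid\omega_s,\dots,\omega_t].
$$
*If $k=t-s+1\le\tau$ and $D_{st}$ is the distance from $0$ to $[s,t]$, then*
$$
\|\phi^f_{st}\|_3\le C\theta^{-k}\theta^{D_{st}/2}+n^{-1/4}.
$$
*Moreover, there is a number $|\bar h|\le C$ such that $\|\phi_{st}^{h-\bar h}\|_3\to0$ for each fixed $s,t$.*

**Proof of Lemma 1.** We treat $z$ one coordinate at a time. Let $W^\tau$ be the indicator that there is no conflict between steps at most $\tau$ apart. A mover conflicts with at most $4A$ movers, so (A1) gives
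$$
\mathsf P(W\ne W^\tau)\le CA\ell^2n^{-0.9}\le n^{-0.89}. \tag{A3}
$$

*Step 1: an operator representation.* Let $\mathcal F_l$ be the space of functions of paths with $l$ steps, with $\mathcal F_0$ the functions of firms. A function in $\mathcal F_l$ acts on a longer path through its last $l$ steps, or through its last firm if $l=0$. On $\bigoplus_{l=0}^\tau\mathcal F_l$ we use the two norms
$$
\|(f_0,\dots,f_\tau)\|_{(q)}=\sum_l\theta^{-l}\|f_l\|_q,\qquad q\in\{4/3,\,12\}.
$$
Write $\mathbf 1=(1,0,\dots,0)$.

Given a path $\gamma$, let $\mathsf E_\gamma$ average over the next step $\omega$. Let $u_k$ be the indicator that $\omega$ conflicts with the $k$-th last step of $\gamma$, and let $\bar u_k=\prod_{i\le k}(1-u_i)$. For $f\in\mathcal F_l$, put $l'=\max(l-1,0)$. Define $\mathcal T_\beta f$ to have the components
$$
\mathsf E_\gamma[e_\beta(\omega)\bar u_{l'}f(\gamma\omega)]\in\mathcal F_{l'},\qquad-\mathsf E_\gamma[e_\beta(\omega)u_k\bar u_{k-1}f(\gamma\omega)]\in\mathcal F_k\quad(l'<k\le\tau),
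$$
and extend linearly.

For $F=(f_l)$, let $[F]_i=\sum_{l\le i\wedge\tau}f_l$, viewed as a function of paths with $i$ steps. Since $\bar u_k=\bar u_{k-1}-u_k\bar u_{k-1}$, the components telescope:
$$
[\mathcal T_\beta F]_i(\gamma)=\mathsf E_\gamma\big[e_\beta(\omega)\,\bar u_{i\wedge\tau}\,[F]_{i+1}(\gamma\omega)\big].
$$
For $g\in\mathcal F_k$ with $k\le\tau$, let $M_g$ send $f\in\mathcal F_l$ to $gf\in\mathcal F_{\max(k,l)}$. Then $[M_gF]_i=g[F]_i$ for $i\ge k$. Put $\sigma_f(F)=\nu(ff_0)$. Iterating the last display gives
$$
\mathsf E\Big[f(j_{-L})W^\tau z(\omega_0)\prod_te_\beta(\omega_t)\Big]=\sigma_f(\mathcal T_\beta^{L+1}M_z\mathcal T_\beta^L\mathbf 1). \tag{A4}
$$
An additional factor $g(\omega_s,\dots,\omega_t)$ is represented by inserting $M_g$ after the operator for step $t$.

*Step 2: the spectrum.* Let $\mathcal T^0_\beta$ keep only the component in $\mathcal F_{l'}$, and put $\mathcal T^0=\mathcal T^0_{\beta_0}$. For $l\ge1$, the operator $\mathcal T^0$ maps $\mathcal F_l$ into $\mathcal F_{l-1}$ without increasing the $L^q$ norm. On $\mathcal F_0$ it equals $P$, and Riesz–Thorin interpolation gives $\|P^t-\nu\|_{L^q\to L^q}\le2\lambda^{t/6}\le2\theta^t$.

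Define the rank-one operator $\Pi^0f=\nu((\mathcal T^0)^lf)\mathbf 1$ for $f\in\mathcal F_l$. Treating $t\le l$ and $t>l$ separately, we obtain in both norms
$$
\|(\mathcal T^0)^t-\Pi^0\|\le2\theta^t,\qquad t\ge0. \tag{A5}
$$
Also, $\|\mathcal T^0_\beta-\mathcal T^0\|\le C|\beta-\beta_0|$.

To bound the remaining components, condition on $\omega$ and the last $l'$ steps of $\gamma$. These determine $f(\gamma\omega)$. By (A1) and $\lambda^\tau\ge n^{-0.9}$, the conditional probability that $u_k=1$ is at most $CA(1/d+n^{-0.1})\lambda^{k-l'}$. With $\varepsilon_n=(A/d+An^{-0.1})^{1/12}$, the component in $\mathcal F_k$ therefore has $L^q$ norm at most $C\varepsilon_n\theta^{2(k-l')}\|f\|_q$. Multiplying by $\theta^{-k}$ and summing over $k$ gives
$$
\|\mathcal T_\beta-\mathcal T_\beta^0\|\le C\varepsilon_n. \tag{A6}
$$

By (A5), the resolvent of $\mathcal T^0$ is bounded by $C$ outside the disc of radius $\theta^{3/4}$ around $0$ and a fixed small disc around $1$. For small $r_0$ and large $C_3$, a Neumann series gives the same bound for $\mathcal T_\beta$. Integrate the resolvent over the two circles. This shows that $\mathcal T_\beta$ has a simple eigenvalue $\rho(\beta)=1+O(r_0+\varepsilon_n)$ with a rank-one spectral projection $\Pi_\beta=\Pi^0+O(r_0+\varepsilon_n)$. Both are analytic in $\beta$ and real for real $\beta$. Once $|\rho|\ge\theta^{1/4}$, it also shows that, in both norms,
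$$
\|\rho(\beta)^{-t}\mathcal T_\beta^t-\Pi_\beta\|\le C\theta^{t/2}. \tag{A7}
$$
The same statements hold for $\mathcal T_\beta^0$. By (A6), its projection differs from $\Pi_\beta$ by at most $C\varepsilon_n$.

*Step 3: parts (i) and (ii).* Choose $K$ so that $\theta^{L/2}\le1/n$. Then decrease $r_0$ and increase $C_3$ until the bounds $n^{0.01}$ in (i) hold. Define $G(\beta)=\sigma_h(\Pi_\beta M_z\Pi_\beta\mathbf 1)$. Part (i) follows from (A3), (A4) and (A7).

Write $\Pi=\Pi_{\beta_0}$. At $\beta_0$ and with $f=1$, the left side of (A4) is zero by reversal, for every $L$. Let $L\to\infty$ with $n$ and $\tau$ fixed. This gives $\sigma_1(\Pi M_z\Pi\mathbf 1)=0$. Since $\Pi$ has rank one and $\sigma_1(\Pi\mathbf 1)$ is close to one,
$$
\Pi M_z\Pi=0. \tag{A8}
$$
In particular, $G(\beta_0)=0$.

Define $G^0$ in the same way from $\mathcal T^0_\beta$. The weights of a move and of the corresponding stay add to one, so $\mathcal T_\beta^0\mathbf 1=\mathbf 1$. For real $\beta$ near $\beta_0$, it follows that $G^0(\beta)$ is the stationary mean of $z$ in the chain with step probabilities $\mathbb Ew_\beta/d_j$.

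At $\beta=\beta_0+y\delta$, write the stationary law of that chain as $\nu_j(1+yf_j+o(y))$. The net flow from $m^-$ to $m^+$ is then $-yc_m(x_m'\delta+\nabla_mf)+o(y)$. By stationarity, the net flow is orthogonal to $\nabla g$ for every $g$. Therefore
$$
-\delta'\partial G^0(\beta_0)\delta=\sum_mc_m(x_m'\delta+\nabla_mf)^2\ge c|\delta|^2
$$
by Assumption 1(iii). Cauchy's estimate gives $\|\partial G(\beta_0)-\partial G^0(\beta_0)\|\le C\varepsilon_n/r_0$, and bounds the second derivatives of $G$ near $\beta_0$ by $C/r_0^2$. Increasing $C_3$ and taking $r$ small proves (ii).

*Step 4: part (iii).* By (A3), replacing $W$ with $W^\tau$ changes $\phi^f_{st}$ by at most $Cn^{0.01-0.89/3}\le n^{-1/4}$ in $L^3$. We bound the resulting function by duality. Take $g=g(\omega_s,\dots,\omega_t)$ with $\|g\|_{3/2}\le1$. Hölder's inequality gives $\|M_gF\|_{(4/3)}\le\theta^{-k}\|F\|_{(12)}$. With $\mathcal R=\mathcal T_{\beta_0}/\rho(\beta_0)$,
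$$
Z^{-1}\mathsf E[fW^\tau zg]=
\begin{cases}
\sigma_f(\mathcal R^{L+1+t}M_{gz}\mathcal R^{L-t}\mathbf 1),&s\le0\le t,\\
\sigma_f(\mathcal R^{L+1}M_z\mathcal R^tM_g\mathcal R^{L-t}\mathbf 1),&s>0,\\
\sigma_f(\mathcal R^{L+1+t}M_g\mathcal R^{-t}M_z\mathcal R^L\mathbf 1),&t<0.
\end{cases}
$$
The powers of $\mathcal R$ are bounded. By (A7) and (A8), $\|\mathcal R^iM_z\mathcal R^{i'}\|\le C\theta^{\min(i,i')/2}$ in both norms. This proves the stated bound.

Finally, take $\bar h=\sigma_h(\Pi\mathbf 1)/\sigma_1(\Pi\mathbf 1)$. Then $\sigma_{h-\bar h}\Pi=0$, so the functional $\sigma_{h-\bar h}\mathcal R^i$ has norm at most $C\theta^{i/2}$. For fixed $s,t$, the leftmost power in each line above tends to infinity, which gives the last claim. $\Box$

**Lemma 2.** *There is $C_4$, depending only on $\kappa$ and $p$, with the following property. Fix $\bar v\ge1$ and $A\ge C_4\bar v$. Let $B$ be the set of movers of an admissible path with at most $\ell$ steps, and let $I_t=\mathbf 1\{m_t\in B\}$. Then for $1\le k\le\ell$,*
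$$
\mathsf E\big[I_1I_k\,\bar v^{\,I_1+\dots+I_k}\big]\le\bar C\,\frac{|B|}n\,(\lambda^{k/2}+n^{-0.45}).
$$

**Proof of Lemma 2.** The case $k=1$ follows from (A1). The set $B$ contains at most one mover from each cell. So a step uses $B$ with probability at most $1/A$ given its initial firm. By reversibility, the same is true given its final firm.

Let $g,\widetilde g$ be functions of one step that vanish unless its mover is in $B$. Then
$$
\mathsf E[\widetilde g(\omega_0)g(\omega_t)]=\langle\widetilde g_{\rm end},P^{t-1}g_{\rm start}\rangle_\nu,
$$
where the subscripts denote conditional means given the final and the initial firm. By the Cauchy–Schwarz inequality, $\|g_{\rm start}\|_2^2\le\|g\|_2^2/A$ and $\nu(g_{\rm start})^2\le C|B|\,\|g\|_2^2/n$, and likewise for $\widetilde g_{\rm end}$. Hence, for $t\le k$, the $t$-step transition operator compressed to such functions has norm at most
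$$
\lambda^{t-1}/A+C|B|/n\le2\lambda_k^{t-1}/A,\qquad\text{where }\lambda_k=\max(\lambda,n^{-0.9/k}).
$$
Composing these operators, for $1=t_0<\dots<t_i=k$ we get
$$
\mathsf E[I_{t_0}\cdots I_{t_i}]\le C\frac{|B|}n\prod_{u=1}^i\frac{2\lambda_k^{t_u-t_{u-1}-1}}A .
$$
Bound the integrand in the lemma by $\bar v^2I_1I_k\prod_{1<t<k}(1+\bar vI_t)$ and expand the product. Its expectation is at most $\bar C|B|n^{-1}(\lambda_k+2\bar v/A)^{k-2}$.

All the $\lambda_k$ lie between $\lambda$ and $\max(\lambda,e^{-0.3/K})<1$. Thus $\lambda_k+2\bar v/A\le\lambda_k^{1/2}$ for large $C_4$, and the lemma follows. $\Box$

**Proof of Theorem 1.** *Step 1: auxiliary signs and a crude bound.* Let $\epsilon_m$ be independent random signs, independent of the data. Let $\xi^*_\beta(\omega)=(1+\epsilon_m)\xi_\beta(\omega)$ for a step with mover $m$, and define $T^*$ by (A2) with $\xi_\beta^*$ in place of $\xi_\beta$. On $\mathcal B$ we have $\mathbb E|\xi_\beta^*|^2\le\bar v$ with $\bar v=Cv$. Choose $C_1$ so that Lemma 2 applies, and then $C_2$ so that Lemma 1 applies.

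Expanding in the signs gives $T^*=\sum_BT_B\prod_{m\in B}\epsilon_m$. Here $T_B$ is the sum of $H_\omega$ over the admissible paths that contain all the movers in $B$. In particular, $T_\emptyset=T$. By inclusion–exclusion,
$$
\widehat V=\sum_{B\ne\emptyset}(-1)^{|B|+1}T_BT_B'. \tag{A9}
$$

Consider the products of $\xi_\beta^*$ along two admissible paths with $i$ common movers. Their covariance is zero if $i=0$, and is at most $2n^{0.02}\bar v^i$ in modulus otherwise. Fix one path, and apply Lemma 2 to the other between its first and last common mover. This gives
$$
\sup_{\mathcal B}\mathbb E|T^*-\mathbb ET|^2\le\bar Cn^{0.02}\ell^3/n\le n^{-0.97}.
$$
By Parseval's identity and (A9), the same bound holds for $\mathbb E|T-\mathbb ET|^2$ and for $\mathbb E\|\widehat V\|$.

Let $F$ be a random analytic function on $\mathcal B$. The mean value property and Cauchy's estimate bound the expected suprema of $|F|$ and $\|\partial F\|$ over $|\beta-\beta_0|\le r_0/4$ by $C\sup_{\mathcal B}\mathbb E|F|$. Put $\widetilde T=\rho^{-\ell}T$. Uniformly on that smaller ball, we obtain
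$$
|\widetilde T-G|+\|\partial\widetilde T-\partial G\|=O_p(n^{-0.47}),\qquad nZ^{-2}\|\partial\widehat V\|=O_p(n^{0.05}). \tag{A10}
$$

*Step 2: approximation by short paths.* In Steps 2–4 we set $\beta=\beta_0$ and replace $z$ by $\delta'z$ for a unit vector $\delta$. Let $S=\sqrt n(T-\mathbb ET)/Z$ and $S^*=\sqrt n(T^*-\mathbb ET)/Z$.

For a path $\gamma=(\omega_s,\dots,\omega_t)$, put
$$
\eta^*_\gamma=(\xi^*(\omega_s)-1)\prod_{s<u<t}\xi^*(\omega_u)\,(\xi^*(\omega_t)-1),
$$
with $\eta_\gamma^*=\xi^*(\omega_s)-1$ if $s=t$. Expand $\prod_t(1+(\xi^*(\omega_t)-1))$ and group the terms by their first and last index. This gives
$$
S^*=\sum_{s\le t}\sqrt n\,\mathsf E\big[\phi^h_{st}\,\eta^*_{(\omega_s,\dots,\omega_t)}\big]. \tag{A11}
$$

For admissible $\gamma$ and $\widetilde\gamma$, we have $\mathbb E\eta^*_\gamma\eta^*_{\widetilde\gamma}=0$ unless the first and last movers of $\widetilde\gamma$ occur in $\gamma$. Otherwise this expectation is at most $\bar v^i$ in modulus, where $i$ is the number of common movers. Let $\phi$ be any function supported on admissible paths with $k$ steps. Use $2|\phi(\gamma)\phi(\widetilde\gamma)|\le\phi(\gamma)^2+\phi(\widetilde\gamma)^2$, symmetry and Lemma 2 to get
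$$
\mathbb E\big(\sqrt n\,\mathsf E[\phi\,\eta^*]\big)^2\le\bar Ck(\lambda^{k/2}+n^{-0.45})\|\phi\|_2^2. \tag{A12}
$$

For $k\le\tau$ we have $n^{-0.45}\le\lambda^{k/2}$. By Lemma 1(iii), the $(s,t)$ term of (A11) then has $L^2$ norm at most
$$
\bar C\sqrt k\,\lambda^{k/4}\big(\theta^{-k}\theta^{D_{st}/2}+n^{-1/4}\big).
$$
For $k>\tau$, the trivial bound $|\phi_{st}^h|\le Cn^{0.01}$ shows that this norm is at most $\bar Cn^{-0.2}$. There are at most $\ell^2$ terms, so the negative powers of $n$ contribute $o(1)$ in total. The remaining series $\sum_{s\le t}\sqrt k\,\theta^{5k}\theta^{D_{st}/2}$ converges. Hence $\mathbb E(S^*)^2\le\bar C$.

Now keep only the terms with $|s|,|t|\le R$, and set each $\phi_{st}^h$ to zero where its modulus exceeds $M$. The second change is controlled by (A12) and the inequality $\|\phi\mathbf 1\{|\phi|>M\}\|_2^2\le\|\phi\|_3^3/M$. Choosing first $R$ and then $M$, we approximate $S^*$ in $L^2$, to any fixed accuracy, by
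$$
U^*=\sum_\gamma\alpha_\gamma\eta^*_\gamma .
$$
The sum is over admissible paths with at most $2R+1$ steps. The coefficients are non-random, and $|\alpha_\gamma|\le\bar C\sqrt n\,\mathsf P(\gamma)$. By (A1),
$$
\sum_\gamma|\alpha_\gamma|\le\bar C\sqrt n,\qquad\max_m\sum_{\gamma\ni m}|\alpha_\gamma|\le\bar C/\sqrt n. \tag{A13}
$$
Averaging over the signs shows that $U=\sum_\gamma\alpha_\gamma\eta_\gamma$ approximates $S$ at least as well, where $\eta_\gamma$ is defined from $\xi$.

*Step 3: asymptotic normality.* The statistic $T$ is affine in each pair $(Y_m^-,Y_m^+)$. Let $g_{mj}$ be its derivative in $Y_{mj}$, evaluated at the means. The first-order term of its Hoeffding decomposition gives $\operatorname{Var}(T)\ge c^*\sum g_{mj}^2$.

The slope enters $T$ only through $Y_{mj}\exp(-X_{mj}'\beta)$, so $\partial\mathbb ET(\beta_0)=-\sum g_{mj}\mathbb EY_{mj}X_{mj}'$. By Lemma 1(i)–(ii) and Cauchy's estimate, this vector has norm at least $cZ$. The Cauchy–Schwarz inequality now gives $\operatorname{Var}(S)\ge c\,c^*$.

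We use the following bound of Barbour, Karoński and Ruciński (1989). Let each centered variable $U_\gamma$ be a function of the independent observations indexed by $\gamma$, and let $\sigma^2=\operatorname{Var}(\sum U_\gamma)$. The bounded-Lipschitz distance between $\sum U_\gamma/\sigma$ and $N(0,1)$ is at most
$$
C\sigma^{-3}\sum\big(\mathbb E|U_{\gamma_1}U_{\gamma_2}U_{\gamma_3}|+\mathbb E|U_{\gamma_1}U_{\gamma_2}|\,\mathbb E|U_{\gamma_3}|\big),
$$
where $\gamma_2$ meets $\gamma_1$ and $\gamma_3$ meets $\gamma_1\cup\gamma_2$.

Our $\eta_\gamma$ have bounded fourth moments, so by (A13) the sum is $O(n^{-1/2})$. Since $U$ approximates $S$ to any fixed accuracy, $S/\sqrt{\operatorname{Var}(S)}\Rightarrow N(0,1)$.

*Step 4: the variance estimator.* For $F=\sum_BF_B\prod_{m\in B}\epsilon_m$, put $\Lambda(F)=\sum_{B\ne\emptyset}(-1)^{|B|+1}F_B^2$. By (A9), $n\widehat V/Z^2=\Lambda(S^*)$. Parseval's identity gives
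$$
\mathbb E|\Lambda(S^*)-\Lambda(U^*)|\le\big[\mathbb E(S^*-U^*)^2\;\mathbb E(S^*+U^*)^2\big]^{1/2}.
$$

The quantity $\Lambda(U^*)$ is a sum over pairs $\gamma,\widetilde\gamma$ that share a mover. Each term is $\alpha_\gamma\alpha_{\widetilde\gamma}$ times a function of the outcomes on $\gamma\cup\widetilde\gamma$ with a bounded second moment. By (A13), the coefficients have total absolute sum at most $\bar C$. Those involving a given mover have absolute sum at most $\bar C/n$. Hence $\operatorname{Var}\Lambda(U^*)\le\bar C/n$, and therefore $\Lambda(S^*)-\mathbb E\Lambda(S^*)\to^p0$.

It remains to find the mean. Paths with no common mover are independent, so
$$
\mathbb E\Lambda(S^*)=\operatorname{Var}(S)+\Lambda(\bar S),\qquad\bar S=\frac{\sqrt n}Z\,\mathsf E\Big[h(j_{-L})Wz(\omega_0)\Big(\prod_t(1+\epsilon_{m_t})-1\Big)\Big].
$$
If $h$ is replaced by a constant, the expression for $\bar S$ vanishes by reversal. We may therefore replace $h$ by $h-\bar h$. Apply (A11) and (A12) with $1+\epsilon_m$ in place of $\xi^*$. The summable bounds of Step 2 still hold, and each fixed term tends to zero by Lemma 1(iii). Thus $|\Lambda(\bar S)|\le\mathbb E\bar S^2\to0$. We conclude that $n\widehat V(\beta_0)/Z^2-\operatorname{Var}(S)\to^p0$.

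*Step 5: the preliminary estimator.* Subtract $\varphi(0)$ from $\varphi$ in (2), which does not change the minimizer. The expectation of the $m$-th term is minimized at the true $\mu_m$, and has second derivative at least $c$ on the parameter set. By Assumption 1(iii), the expected objective exceeds its minimum by at least $cn|\beta-\beta_0|^2$.

Let $\Gamma$ be the supremum of the absolute deviation of the objective from its mean. Symmetrization and the contraction inequality for Rademacher averages (Ledoux and Talagrand, 1991, Theorem 4.12) give
$$
\mathbb E\Gamma\le4\sum_\pm\mathbb E\sup\Big|\sum_m\epsilon_mY_m^\pm\mu_m\Big|\le C\sqrt v\Big(\sqrt n+\sum_j\sqrt{d_j}\Big)\le C\sqrt v\Big(\sqrt n+\frac{2n}{\sqrt d}\Big).
$$
The Efron–Stein inequality gives $\operatorname{Var}\Gamma\le Cvn$. Hence $|\widetilde\beta-\beta_0|^2\le C\sqrt{v/d}+o_p(1)$. For large $C_2$, we have $|\widetilde\beta-\beta_0|\le r/3$ with probability approaching one.

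*Step 6: conclusion.* We return to vector notation. The functions $T$ and $\widetilde T$ have the same roots in the real ball of radius $r$ around $\beta_0$. By Lemma 1(ii) and (A10), $-\widetilde T$ is strongly monotone on this ball with probability approaching one, and $\widetilde T(\beta_0)=O_p(n^{-0.47})$. Brouwer's theorem and monotonicity then give exactly one root in the ball, at distance $O_p(n^{-0.47})$ from $\beta_0$. By Step 5, this root is $\widehat\beta$.

Lemma 1 gives $\sqrt n\,\mathbb ET(\beta_0)/Z\to0$. Expanding $\widetilde T$ around $\beta_0$, we get
$$
\sqrt n(\widehat\beta-\beta_0)=-\partial G(\beta_0)^{-1}S+o_p(1).
$$
Since $\ell\,|\widehat\beta-\beta_0|\to^p0$, we have $\rho(\widehat\beta)^\ell/Z\to^p1$. Since $\widetilde T(\widehat\beta)=0$, it follows that $\partial T(\widehat\beta)/Z-\partial G(\beta_0)\to^p0$. By (A10) and Step 4, $n\widehat V(\widehat\beta)/Z^2-\operatorname{Var}(S)\to^p0$.

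The singular values of $\partial G(\beta_0)$ and $\operatorname{Var}(S)$ are bounded away from zero and infinity. Step 3 and the Cramér–Wold device, applied along subsequences on which these matrices converge, finish the proof. $\Box$

**Proof of Theorem 2.** In this proof and the next, constants may depend on anything that is fixed as $n$ grows. We vary only the first coordinate of the slope, so we take $p=1$.

Choose $\pi\in(1/v,1)$, with $\pi(\bar d-1)<1$ in case (a). Choose $\alpha\in(0,\varepsilon)$ so small that $\pi(1+\alpha)<1$ and $(1+\alpha^2)/(\pi(1-\alpha))<v$.

*Step 1: active movers.* Draw independent random signs $\chi_m$. Given these, make mover $m$ *active* with probability $\pi(1+\alpha\chi_m)$, independently across $m$. Unconditionally, the active set $O$ contains each mover independently with probability $\pi$.

Given $O$, the $\chi_m$ are still independent. Their mean is $\alpha$ for active movers and $-\pi\alpha/(1-\pi)$ for the others. Hence $g_m=\pi+(1-\pi)\chi_m/\alpha$ satisfies
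$$
\mathbb E[g_m\mid O]=\mathbf 1\{m\in O\}. \tag{A14}
$$

Let $k=\lfloor c_1\log n\rfloor$ for a small $c_1>0$. Call a connected set $\mathcal C$ of movers *good* if $|\mathcal C|\le k$ and some function $f^{\mathcal C}$ on its firms satisfies $\nabla_mf^{\mathcal C}=-x_m$ for all $m\in\mathcal C$. Normalize $f^{\mathcal C}$ to vanish at one of these firms. Every tree with at most $k$ movers is good. In case (b), every connected set with at most $k$ movers is good.

Let $N_{\rm bad}$ count the active movers whose connected component in $O$ is not good. The size of the component of a given mover has an exponential tail. In case (a), this follows by comparison with a subcritical branching process. In case (b), each link of the ring is broken independently with a fixed positive probability. In case (a) with $c_1\le c_0$, small components that contain a cycle account for at most $kn^{1-c_0}$ movers. In both cases, therefore, $\mathbb EN_{\rm bad}\le n^{1-c_2}$ for some $c_2>0$.

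*Step 2: the two priors.* Let $\partial\mathcal C$ be the set of movers outside $\mathcal C$ that are attached to its firms. Define
$$
\psi_j=\sum_{\mathcal C\text{ good, touching }j}f^{\mathcal C}_j\prod_{m\in\mathcal C}g_m\prod_{m\in\partial\mathcal C}(1-g_m).
$$
This is a function of $\chi$ alone. Degrees are bounded, so $|\psi_j|\le C^k$, and each $\chi_m$ affects at most $C^k$ of the $\psi_j$. By (A14), $\mathbb E[\psi_j\mid O]$ equals $f_j^{\mathcal C}$ if $j$ lies in a good component $\mathcal C$ of $O$, and equals zero otherwise. Thus
$$
\sum_{m\in O}\big(\mathbb E[x_m+\nabla_m\psi\mid O]\big)^2\le CN_{\rm bad}. \tag{A15}
$$

For $\Delta\in\{0,\,2n^{-1/2+\delta}\}$, set
$$
\beta_0=\Delta,\qquad b_j=e^{\Delta\psi_j},\qquad\mu_m=\Delta(x_m+\nabla_m\psi),\qquad t_m=\alpha^{-1}\tanh(\mu_m/2).
$$
Choose $c_1$ so that every factor $C^k$ in this proof is at most $n^{1/4}$. Then choose $\delta<\min(1/8,c_2/2)$. It follows that $\max_j|b_j-1|$ and $\max_m|t_m|$ tend to zero, uniformly in $\chi$.

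Set $Y_m^\pm=0$ for inactive movers and $Y_m^\pm=(1\pm\alpha s_m)/\pi$ for active ones. Here the $s_m$ are signs that are independent given $(\chi,O)$, with means $t_m$. Given $\chi$, the pairs of outcomes are independent and
$$
\mathbb E[Y_m^\pm\mid\chi]=(1+\alpha\chi_m)\big(1\pm\tanh(\mu_m/2)\big).
$$
The ratio of the two means is $e^{\mu_m}$, so (1) holds with $a_m=1+\alpha\chi_m+o(1)$. The relative second moments are at most $(1+\alpha^2)/(\pi(1-\alpha))+o(1)<v$. Thus every $\chi$ gives a member of $\mathcal M(v,\varepsilon)$.

The outcomes are bounded. The sum and the difference of each pair have variances bounded away from zero, and their correlation tends to zero. So Assumption 2(ii) also holds.

*Step 3: the priors cannot be distinguished.* The data are equivalent to $O$ and $(s_m)_{m\in O}$, and the law of $O$ is the same under both priors. Given $O$, the signs are uniform when $\Delta=0$. For the other value of $\Delta$, let $\widetilde t$ be an independent copy of $t$ given $O$. One plus the conditional chi-square divergence equals
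$$
\mathbb E\Big[\prod_{m\in O}(1+t_m\widetilde t_m)\,\Big|\,O\Big]\le\mathbb E\Big[\exp\Big(\sum_{m\in O}t_m\widetilde t_m\Big)\,\Big|\,O\Big].
$$
Changing one $\chi_m$, or its copy, changes the exponent by at most $\Delta^2C^k$. The Azuma–Hoeffding bound on the moment generating function shows that the right side is at most
$$
\exp\Big(\sum_{m\in O}(\mathbb E[t_m\mid O])^2+n\Delta^4C^k\Big).
$$
By (A15) and $|\tanh y-y|\le|y|^3$, this exponent is at most $C\Delta^2N_{\rm bad}+n\Delta^4C^k$, which tends to zero in probability. Hence the total variation distance between the two mixtures tends to zero. The two slopes differ by $2n^{-1/2+\delta}$, so no estimate is at distance less than $n^{-1/2+\delta}$ from both. The theorem follows. $\Box$

**Proof of Theorem 3.** Now $\mathsf P$ is the law of the stationary non-backtracking walk, which is invariant under reversal. Let $Q$ be its transition operator on moves, and let $W$ be the indicator that no firm is visited twice. Fix $\lambda<1$ larger than both $v/(d-1)$ and $(d-1)^{-1/2}$. Set $\theta=\lambda^{1/24}$ and $\bar v=\lambda(d-1)>v$, and choose $K$ so that $\theta^{L/2}\le1/n$.

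*Step 1: the networks.* Let $\mathcal G_n$ consist of the graphs with the following three properties. Each holds with probability approaching one.

(G1) $\|Q^t-\mathsf E\|_{L^2\to L^2}\le C\lambda^t$. By Friedman (2008), the non-trivial adjacency eigenvalues $\lambda_i$ are at most $2\sqrt{d-1}+o(1)$ in modulus. By Lubetzky and Peres (2016, Proposition 3.1), $(d-1)Q$ is unitarily similar on mean-zero functions to a direct sum of entries $\pm1$ and bounded triangular $2\times2$ blocks. The diagonal entries of these blocks solve $y^2-\lambda_iy+d-1=0$.

(G2) Every ball of radius $\lfloor\frac15\log_{d-1}(2n/d)\rfloor$ contains at most one cycle (Lubetzky and Sly, 2010, Lemma 2.1).

(G3) $\mathsf P(W=0)\le n^{-0.89}$. Exposing the configuration model along the walk shows that this probability has mean at most $C\ell^2/n$. The graph is simple with probability bounded away from zero, so Markov's inequality applies.

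*Step 2: the mean.* For a move $\omega=(j,m,k)$, the expected weight is
$$
e_\beta(\omega)=a_mb_k\exp(-X_{mk}'(\beta-\beta_0))=1+O(\varepsilon+r_0)\quad\text{on }\mathcal B.
$$
Put $\mathcal T_\beta F=Q(e_\beta F)$, acting on $L^{4/3}$ and $L^{12}$. By (G1) and interpolation, $\|Q^t-\mathsf E\|\le C\theta^t$ in both spaces. The resolvent argument of Lemma 1 therefore gives $\rho$, $\Pi_\beta$ and (A7) for small $r_0$ and $\varepsilon$.

Let $M_z$ be multiplication by $z$, and let $\sigma_f(F)=\mathsf E[f(j_1)F(\omega_0)]$. By the Markov property, (A4) holds with $W^\tau$ replaced by one. Together with (G3), this proves Lemma 1(i) for $T_{NB}$ and $G=\sigma_1(\Pi_\beta M_z\Pi_\beta1)$.

The product $b_{j_{-L}}\prod_te_{\beta_0}(\omega_t)$ is unchanged by reversal. Using $\sigma_b$ in the argument for (A8), we again get $\Pi M_z\Pi=0$ and $G(\beta_0)=0$.

Let $G^0$ be the function $G$ when all effects equal one. Then $|G-G^0|\le C\varepsilon$ on $\mathcal B$. Differentiating the limit of (A4), and then using reversal, gives
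$$
-\partial G^0(\beta_0)=\sum_{t\in\mathbb Z}\mathsf E[z(\omega_0)X_{m_tj_{t+1}}']=\frac12\sum_{t\in\mathbb Z}\mathsf E[z(\omega_0)z(\omega_t)'].
$$
Gradients telescope along the walk. So this long-run variance is unchanged when $z$ is replaced by its residual $z^\perp$ from a projection on gradients. The residual sums to zero over the moves out of each firm, which implies $Qz^\perp=z^\perp/(d-1)$. Hence
$$
-\delta'\partial G^0(\beta_0)\delta=\frac d{2(d-2)}\,\mathsf E(\delta'z^\perp)^2\ge\frac{|\delta|^2}{2\kappa}.
$$
Cauchy's estimate now gives Lemma 1(ii) for a fixed $r$ and all small $\varepsilon$.

*Step 3: overlaps.* Let $B$ be the set of movers of a self-avoiding path with at most $\ell$ steps. Consider another self-avoiding path, with $k\le\ell$ steps. Cut both into a bounded number of pieces no longer than the radius in (G2). The intersection of two pieces has at most two components, since otherwise their union would contain two cycles within one ball. Thus the second path uses $B$ during a bounded number of runs of consecutive steps.

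The first step uses $B$ with probability $|B|/n$. Each continuation of a run has conditional probability at most $1/(d-1)=\lambda/\bar v$. By (G1), a new run that starts $u$ steps after the previous one ended has conditional probability at most $C|B|(\lambda^u+1/n)$. Summing over the at most $k^C$ patterns of runs gives
$$
\mathsf E\big[W I_1I_k\,\bar v^{\,I_1+\dots+I_k}\big]\le C(k|B|)^Cn^{-1}(\lambda^k+1/n), \tag{A16}
$$
where $W$ refers to these $k$ steps. For small $r_0$ and $\varepsilon$, the weights have second moments at most $\bar v$ on $\mathcal B$. Repeat Step 1 of the proof of Theorem 1 without the auxiliary signs, with (A16) in place of Lemma 2. This gives the first bound in (A10) for $T_{NB}$.

*Step 4: the variance at $\beta_0$.* Write each weight as $e_{\beta_0}\xi$, where $\xi=Y_{mk}/\mathbb EY_{mk}$. Expansion (A11) then holds for $S=\sqrt n(T_{NB}-\mathbb ET_{NB})/Z$, with $\eta$ defined from $\xi$ and
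$$
\phi_{st}=Z^{-1}\mathsf E\Big[Wz(\omega_0)\prod_ue_{\beta_0}(\omega_u)\,\Big|\,\omega_s,\dots,\omega_t\Big].
$$
By (G3), dropping $W$ changes $\phi_{st}$ by at most $n^{-1/4}$ in $L^3$. For $\|g\|_{3/2}\le1$, Hölder's inequality shows that the map
$$
F\mapsto\rho(\beta_0)^{-k}\,\mathsf E\Big[g\prod_{u=s}^te_{\beta_0}(\omega_u)\,F(\omega_t)\,\Big|\,\omega_{s-1}\Big]
$$
has norm at most $(1+C\varepsilon)^k$ from $L^{12}$ to $L^{4/3}$. Insert it in place of steps $s,\dots,t$, and use (A7) and (A8) as in Step 4 of Lemma 1. This gives $\|\phi_{st}\|_3\le C(1+C\varepsilon)^k\theta^{D_{st}/2}+n^{-1/4}$ for all $k\le\ell$.

The argument for (A12), with (A16) in place of Lemma 2, now yields
$$
(\mathbb E|S|^2)^{1/2}\le C\sum_{s\le t}k^C(\lambda^{k/2}+n^{-1/2})\big[(1+C\varepsilon)^k\theta^{D_{st}/2}+n^{-1/4}\big].
$$
This is bounded if $\varepsilon$ is so small that $(1+C\varepsilon)\lambda^{1/2}<1$ and $(1+C\varepsilon)^\ell\le n^{0.01}$.

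Take also $\varepsilon\le r/3$, so that the origin can serve as the preliminary estimator. Step 6 of the proof of Theorem 1 then gives $\sqrt n(\widehat\beta_{NB}-\beta_0)=-\partial G(\beta_0)^{-1}S+o_p(1)=O_p(1)$. $\Box$
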